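\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{conj}[lemma]{Conjecture}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{defn}[lemma]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Gal}{Gal}
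\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ima}{Im}

\numberwithin{equation}{section}

\title{Covering radius for curves with a modular embedding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a hyperbolic curve defined over $\Qbar$, and normalize its universal covering by a disc so that the value and the derivative at the origin are algebraic. Lang conjectured that the radius of the disc is then transcendental. We prove this at every algebraic point of every curve whose Fuchsian group admits a modular embedding. This covers Shimura curves, curves uniformized by subgroups of triangle groups, such as the Fermat and Hurwitz curves, and Teichm\"uller curves. Earlier results were confined to points with complex multiplication. We also show that these are the only algebraic points at which the second derivative of the covering map is algebraic, and we prove a similar transcendence statement for the Kobayashi metric of Hilbert modular varieties.
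\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

Schneider's Theorem \cite{Sch37} asserts that the nonzero periods of an elliptic curve with algebraic invariants are transcendental. Thus, once the uniformization of the curve is normalized algebraically at the origin, its global scale is a transcendental number. When the universal covering of a curve is a disc, the global scale is the radius of that disc, and one can ask whether the same phenomenon occurs. In this paper we show that it does for the curves which admit a modular embedding. Throughout, $\Qbar$ is the algebraic closure of $\Q$ in $\CC$.

Let $C$ be a smooth connected curve over $\Qbar$, projective or not, which is hyperbolic. Let $P\in C(\Qbar)$ and let $t\in\Qbar(C)$ be a local parameter at $P$.

\begin{defn}\label{def:radius}
The covering radius $R=R(C,P,t)$ is the unique positive number for which there is a holomorphic covering map $\varphi:\{z\in\CC,\ |z|<R\}\to C(\CC)$ with
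$$
\varphi(0)=P\qquad\text{and}\qquad t(\varphi(z))=z+bz^2+\cdots .
$$
We call $b=b(C,P,t)$ the second coefficient.
\end{defn}

A change of $t$ multiplies $R$ by an algebraic number. For the metric of curvature $-1$, the tangent vector $d/dt$ at $P$ has length $2/R$. The following conjecture goes back to a question of Lang on curves of genus at least two.

\begin{conj}[Lang \cite{Lan71}]\label{conj:lang}
The covering radius $R(C,P,t)$ is transcendental.
\end{conj}

The first cases were obtained by Wolfart and W\"ustholz \cite{WW85}. They treated curves with many automorphisms, centered at the fixed points of the automorphisms, and Shimura curves, centered at their CM points. See also \cite{CW90} and \cite{AS16}, and see \cite{GUY} for CM points of Shimura varieties of higher dimension. To our knowledge, in every case where the conjecture has been proved, the point $P$ is attached to an abelian variety with complex multiplication. At such a point the radius is, up to an algebraic factor, a quotient of two periods, and W\"ustholz's analytic subgroup theorem \cite{Wus89} applies. At the other points of the same curves, $\pi R$ is a Hermitian form in the periods. The algebraicity of $R$ is then a \emph{quadratic} relation between periods, which that theorem does not cover.

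We now describe the curves that we consider. Let $F\subset\R$ be a totally real number field and let $B$ be a quaternion algebra over $F$. We denote by $\Sigma$ the set of embeddings $F\to\R$ at which $B$ splits, and we assume that $\Sigma$ contains the inclusion $\sigma_0$. For $\sigma\in\Sigma$ we choose an isomorphism $B\otimes_\sigma\R\simeq\mathrm{M}_2(\R)$. If $\cO$ is an order of $B$, the group $\cO^1$ of its elements of reduced norm one acts on $\HH^\Sigma$, where $\HH$ is the upper half plane. We regard $\cO^1$ as a subgroup of $\mathrm{SL}_2(\R)$ through $\sigma_0$.

\begin{defn}\label{def:modemb}
The curve $C$, with $C(\CC)=\Gamma\backslash\HH$, admits a modular embedding if, for suitable data as above,
\begin{itemize}
\item a subgroup of finite index of $\Gamma$ lifts to a subgroup $\Gamma'$ of $\cO^1$, and
\item there is a $\Gamma'$-equivariant holomorphic map $f:\HH\to\HH^\Sigma$ whose component at $\sigma_0$ is the identity.
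\end{itemize}
\end{defn}

We refer to \cite{SW00} and \cite{Kuc15} for this notion. It holds when $\Gamma$ is commensurable with a group of one of the following kinds:
\begin{itemize}
\item \textbf{Arithmetic groups:} here $\Sigma=\{\sigma_0\}$.
\item \textbf{Triangle groups:} this is a theorem of Cohen and Wolfart \cite[p.~96]{CW90}.
\item \textbf{Lattice Veech groups:} this is a theorem of M\"oller \cite[Corollary 2.11]{Mol06}.
\end{itemize}

Our main result is Conjecture \ref{conj:lang} for these curves, with no restriction on the point.

\begin{thm}\label{thm:radius}
Let $C$ be a hyperbolic curve over $\Qbar$ which admits a modular embedding. Then $R(C,P,t)$ is transcendental for every $P\in C(\Qbar)$ and every local parameter $t\in\Qbar(C)$ at $P$.
\end{thm}

A point of $\HH^\Sigma$ is a \emph{CM point} if it is fixed by an element of $B^\times\setminus F^\times$. We say that $P$ is a CM point if $f$ maps a lift of $P$ to a CM point. The second coefficient detects these points.

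\begin{thm}\label{thm:second}
Keep the hypotheses of Theorem \ref{thm:radius}. The second coefficient $b$ is algebraic if and only if $P$ is a CM point. If $P$ is not a CM point, then $1$, $b$ and $1/R$ are linearly independent over $\Qbar$.
\end{thm}

\begin{remark}
Regard $t$ as a function of $\tau\in\HH$ and put $g=dt/d\tau$. Then $2b$ is the value of the nearly holomorphic function $g^{-2}\bigl(g'+\frac{2g}{\tau-\bar\tau}\bigr)$. The algebraicity of such values at CM points is classical, see \cite{Shi75}. The content of Theorem \ref{thm:second} is the converse. For the modular curve, the question of a converse was raised by Katz \cite{Kat76}.
\end{remark}

Both theorems are special cases of a statement in which the base has any dimension and the map $f$ need not be a uniformization.

\begin{defn}\label{def:period}
Let $Z$ be a smooth connected quasi-projective variety over $\Qbar$ and let $\widetilde Z$ be the universal covering of $Z(\CC)$. A quaternionic period map on $Z$ consists of a homomorphism $\rho:\pi_1(Z(\CC))\to\cO^1$, whose image acts irreducibly on $\CC^2$, and of a $\rho$-equivariant holomorphic map $f=(f_\sigma):\widetilde Z\to\HH^\Sigma$. We write $f_0=f_{\sigma_0}$.
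\end{defn}

\begin{thm}\label{thm:general}
Let $(\rho,f)$ be a quaternionic period map on $Z$ and let $P\in Z(\Qbar)$. Let $\partial$ be a vector field defined over $\Qbar$ on a Zariski neighbourhood of $P$, such that $\partial f_0$ does not vanish above $P$. Consider, near $P$, the real analytic function
$$
R=\frac{2\Ima f_0}{|\partial f_0|}.
$$
\begin{enumerate}
\item The number $R(P)$ is transcendental.
\item If $P$ is not a CM point, then $1$, $R(P)$ and $\partial R(P)$ are linearly independent over $\Qbar$.
\item If $P$ is a CM point, then $\partial R(P)/R(P)$ is algebraic.
\end{enumerate}
\end{thm}

The next two corollaries give concrete cases.

\begin{cor}\label{cor:curves}
Conjecture \ref{conj:lang} holds at every algebraic point of the following curves:
\begin{enumerate}
\item the Fermat curves of degree at least $4$, the Hurwitz curves, and more generally the projective curves of genus at least $2$ which are Galois coverings of $\mathbb{P}^1$ branched over three points;
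\item the finite \'etale coverings of $\mathbb{P}^1\setminus\{0,1,\infty\}$.
\end{enumerate}
In particular, every curve over $\Qbar$ has a dense open subset for which the conjecture holds.
\end{cor}

\begin{cor}\label{cor:kobayashi}
Let $Z$ be a quasi-projective variety over $\Qbar$ with $Z(\CC)=\Gamma\backslash\HH^\Sigma$, where $\Gamma$ is a torsion-free subgroup of finite index of $\cO^1$; for instance, a Hilbert modular variety. Then every nonzero tangent vector of $Z$ defined over $\Qbar$ has transcendental Kobayashi length.
\end{cor}

Our method does not apply to curves without a modular embedding, and for them Conjecture \ref{conj:lang} remains open.

Let us outline the proof. The pair $(P,\overline P)$ defines a point of an orthogonal Shimura variety, and $R$ is the pairing of a rational vector with an algebraic vector $\xi$ of the standard flat bundle. If $R$ is algebraic, then $\xi$ can be modified so as to lie in a rational hyperplane $W$ of the Hodge structure $U$ that it generates. We consider the Hecke translates of $\xi$ of level $\ell^j$, which form a Galois stable set of small height. Their number is governed by the pointwise stabilizer of $U$, while the number of pieces of horizontal leaves needed to cover them is governed by the stabilizer of $W$. After a positive definite space has been added to the quadratic space, the second number is exponentially smaller than the first. An interpolation determinant shows that algebraic points of small height cannot be so concentrated.

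Several ingredients have well-known antecedents. Indices of pointwise stabilizers in $\ell$-adic classical groups were estimated from their codimensions, in the study of torsion points, by Hindry and Ratazzi \cite{HR12} and, for orthogonal groups, by Cantoral Farf\'an \cite[Section 2]{CF17}. Lemma \ref{lem:volume} is a count of this kind. Enlarging a quadratic space by a definite summand is a familiar device, used for instance by Borcherds \cite{Bor98}. Interpolation determinants are due to Laurent \cite{Lau91}, and interpolation estimates on algebraic groups to Masser \cite{Mas83} and Fischler \cite{Fis05}. For other applications of transcendence methods to foliations, see \cite{Bos01} and \cite{Bin22}.

The plan is the following. Section \ref{sec:groups} contains the computations in $\ell$-adic orthogonal groups. In Section \ref{sec:foliations} we bound the concentration of algebraic points on the leaves of a foliation. Section \ref{sec:shimura} describes the flat bundle of an orthogonal Shimura variety and its Hecke orbits. Theorem \ref{thm:general} is proved in Section \ref{sec:main}, and the last section deduces Theorems \ref{thm:radius} and \ref{thm:second} and the corollaries.

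\section{Lemmas on orthogonal groups}\label{sec:groups}

Let $\ell$ be an odd prime and let $\Lambda$ be a free $\Z_\ell$-module of rank $N$ with a unimodular symmetric bilinear form. We put $\cG=\SO(\Lambda\otimes\Q_\ell)$ and $\cK=\SO(\Lambda)$. For a subspace $W$ of $\Lambda\otimes\Q_\ell$ we denote by $\cG_W$ its pointwise stabilizer in $\cG$, and we put $\cK_W=\cK\cap\cG_W$. We set
$$
\nu(r)=r(N-r-1).
$$

Suppose given an orthogonal decomposition $\Lambda=\Lambda_1\oplus\Lambda_2$, where $\Lambda_1$ has rank $n$ and $N>2n$. Let $U=\Lambda_1\otimes\Q_\ell$. Unimodular forms over $\Z_\ell$ are classified by their rank and discriminant, so there is a linear map $\phi:\Lambda_1\to\Lambda_2$ such that $\pair{\phi u}{\phi u'}=-\pair{u}{u'}$. The submodules $\Lambda^\pm=\{u\pm\phi u,\ u\in\Lambda_1\}$ are totally isotropic, and
$$
\Lambda=\Lambda^+\oplus\Lambda^-\oplus\Lambda^0,
$$
where $\Lambda^0$ is the orthogonal complement of $\phi\Lambda_1$ in $\Lambda_2$. We define $a\in\cG$ by
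\begin{equation}\label{eq:a}
a=\ell^{-1}\ \text{on }\Lambda^+,\qquad a=\ell\ \text{on }\Lambda^-,\qquad a=1\ \text{on }\Lambda^0 .
\end{equation}

\begin{lemma}\label{lem:volume}
Let $W\subset U$ be a subspace of dimension $r\geq1$, and fix a Haar measure on $\cG_W$. There is a constant $c_W>0$ such that, for every $j\geq1$,
$$
\vol\bigl(\cG_W\cap a^j\cK a^{-j}\bigr)=c_W\,\ell^{-j\nu(r)}.
$$
\end{lemma}

\begin{proof}
For a symmetric $r\times r$ matrix $Q$, let $X_Q$ be the set of linearly independent $r$-tuples in $\Lambda\otimes\Q_\ell$ with Gram matrix $Q$. The Gram map is a submersion on independent tuples. Therefore the additive Haar measures on tuples and on symmetric matrices induce a $\cG$-invariant measure $\mu_Q$ on the fibre $X_Q$. Put $m=\ell^j$. Multiplication by $m$ scales these two Haar measures by $m^{-rN}$ and $m^{-r(r+1)}$ respectively. Hence, for $E\subset X_Q$,
\begin{equation}\label{eq:scaling}
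\mu_{m^2Q}(mE)=m^{-\nu(r)}\mu_Q(E).
\end{equation}

Let $w$ be a basis of $W\cap\Lambda$ and let $Q$ be its Gram matrix. By Witt's theorem $X_Q=\cG/\cG_W$. In particular $\cG_W$ is unimodular. Integrating the characteristic function of $\cK a^{-j}$ first along the cosets of $\cG_W$ and then over $X_Q$, we find that the product
\begin{equation}\label{eq:unfold}
\mu_Q(\cK a^{-j}w)\cdot\vol\bigl(\cG_W\cap a^j\cK a^{-j}\bigr)
\end{equation}
is a positive constant independent of $j$.

For $u\in\Lambda_1$ we have
$$
ma^{-j}u=\tfrac12\bigl(m^2(u+\phi u)+(u-\phi u)\bigr).
$$
So $ma^{-j}w$ lies in the set $X^{\circ}$ of tuples in $\Lambda^r$ which are independent modulo $\ell$ and have Gram matrix $m^2Q$. By Witt's theorem over $\Z_\ell$ (see \cite[\S4]{Kne02}), the orthogonal group of $\Lambda$ is transitive on $X^\circ$. Since $N>2r$, the orthogonal complement of such a tuple is not totally isotropic modulo $\ell$. Thus some reflection of $\Lambda$ fixes the tuple, and $\cK$ is transitive on $X^\circ$ as well.

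By Hensel's lemma, $\mu_{m^2Q}(X^\circ)$ is a fixed constant times the number of independent tuples in $\Lambda/\ell\Lambda$ with Gram matrix zero. It does not depend on $j$. By \eqref{eq:scaling}, the measure $\mu_Q(\cK a^{-j}w)$ is proportional to $m^{\nu(r)}$, and \eqref{eq:unfold} gives the result.
\end{proof}

\begin{lemma}\label{lem:cosets}
For every $j\geq1$ we have $\cG_U\cap a^j\cK a^{-j}\subset\cK$. Moreover, with implied constants independent of $j$,
$$
\ell^{j\nu(n)}\ll|\cK_Ua^j\cK/\cK|\leq|\cK a^j\cK/\cK|\ll\ell^{j\nu(n)}.
$$
\end{lemma}

\begin{proof}
Put $m=\ell^j$. The lattice $a^j\Lambda=m^{-1}\Lambda^+\oplus m\Lambda^-\oplus\Lambda^0$ meets $U^\perp$ in $\Lambda'=m\phi\Lambda_1\oplus\Lambda^0$. Let $g\in\cG_U$ preserve $a^j\Lambda$. Then $g\Lambda^0\subset\Lambda'\subset\Lambda_2$, and for $u\in\Lambda_1$ we have
$$
g\phi u-\phi u=(g-1)(u+\phi u)\in m\Lambda'\subset\Lambda_2.
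$$
Hence $g\in\cK$. It follows that $|\cK_Ua^j\cK/\cK|$ is the index of $\cG_U\cap a^j\cK a^{-j}$ in $\cK_U$, and the lower bound comes from Lemma \ref{lem:volume}.

Let $\cK'\subset\cK$ be the principal congruence subgroup of level $\ell$. In the Lie algebra $\bigwedge^2\Lambda$, the element $a$ contracts $\Lambda^-\wedge\Lambda^0$ by $\ell$ and $\bigwedge^2\Lambda^-$ by $\ell^2$, and it contracts no other eigenspace. The Iwahori factorization of $\cK'$ then gives
$$
[\cK':\cK'\cap a^j\cK'a^{-j}]=m^{n(N-2n)+n(n-1)}=m^{\nu(n)}.
$$
Therefore $|\cK a^j\cK/\cK|\leq[\cK:\cK']\,m^{\nu(n)}$.
\end{proof}

We will apply these lemmas to a hyperplane $W$ of $U$. The two exponents then differ by
\begin{equation}\label{eq:gap}
\nu(n)-\nu(n-1)=N-2n>0.
\end{equation}

\section{Algebraic foliations}\label{sec:foliations}

Let $k\subset\CC$ be a number field and let $Y\subset\A^M_k$ be a smooth closed subvariety. Let $\partial_1,\dots,\partial_d$, with $d\geq1$, be commuting $k$-derivations of $k[Y]$ which are linearly independent at every point. We lift them to derivations of $k[X]=k[X_1,\dots,X_M]$. Each lift raises degrees by a bounded amount. For $\alpha\in\N^d$ we put $\partial^\alpha=\partial_1^{\alpha_1}\cdots\partial_d^{\alpha_d}$. The leaf through $y\in Y(\CC)$ is parametrized, for small $u\in\CC^d$, by the flow $\Phi_y$, which satisfies
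\begin{equation}\label{eq:flow}
f(\Phi_y(u))=\sum_\alpha\partial^\alpha f(y)\frac{u^\alpha}{\alpha!}\qquad(f\in\CC[X]).
\end{equation}
An irreducible algebraic curve in $Y_\CC$ is \emph{horizontal} if its tangent line at a general point lies in the span of the $\partial_i$. We call a point of $Y(\CC)$ \emph{free} if it lies on no horizontal algebraic curve.

\subsection{Interpolation}

The first lemma is a standard regularity statement, compare \cite{CP99}. We include a short proof.

\begin{lemma}\label{lem:regularity}
Let $\mathfrak a\subset\CC[X]$ be an ideal generated by polynomials of degree at most $D$, and let $\Omega$ be a finite set of isolated zeros of $\mathfrak a$. Then the polynomials of degree at most $MD$ map onto $\prod_{z\in\Omega}(\CC[X]/\mathfrak a)_z$.
\end{lemma}

\begin{proof}
The points of $\Omega$ are still isolated zeros of $M$ general linear combinations $g_1,\dots,g_M$ of the generators. It is enough to treat $\mathcal A=\prod_{z\in\Omega}\bigl(\CC[X]/(g_1,\dots,g_M)\bigr)_z$. Write
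$$
g_i(X)-g_i(X')=\sum_l g_{il}(X,X')(X_l-X'_l),\qquad\deg g_{il}<D,
$$
and let $\theta$ be the image of $\det(g_{il})$ in $\mathcal A\otimes\mathcal A$. By Cramer's rule $(X_l-X_l')\theta=0$ for all $l$. Consequently the map
$$
\Theta:\mathcal A^\vee\to\mathcal A,\qquad\lambda\mapsto(1\otimes\lambda)\theta,
$$
is $\mathcal A$-linear. The simple submodules of $\mathcal A^\vee$ are spanned by the evaluations at the points $z\in\Omega$, and $\Theta$ sends the evaluation at $z$ to $\det(g_{il}(X,z))$. Since $g_i=\sum_lg_{il}(X,z)(X_l-z_l)$, this determinant generates the socle of the complete intersection $\mathcal A_z$, by a theorem of Tate (see \cite[\S2]{dSRS97}). In particular it is not zero. Hence $\Theta$ is injective, and therefore bijective. Its image consists of classes of polynomials of degree at most $MD$.
\end{proof}

\begin{lemma}\label{lem:interpolation}
There is a constant $c_1$ with the following property. Let $\Omega\subset Y(\CC)$ be a set of $s\geq1$ free points and put $L=2^d(d+1)s$. Then the linear map
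$$
f\longmapsto\bigl(\partial^\alpha f(z)\bigr)_{z\in\Omega,\ |\alpha|\leq L}
$$
is surjective on the space of polynomials of degree at most $c_1L$.
\end{lemma}

\begin{proof}
Let $\mathcal W$ be the space of polynomials $f$ of degree at most $L$ such that $\partial^\alpha f(z)=0$ for all $z\in\Omega$ and $|\alpha|\leq2L$. Its codimension among the polynomials of degree at most $L$ is at most
\begin{equation}\label{eq:codim}
s\binom{2L+d}{d}\leq2^ds\binom{L+d}{d}<\binom{L+d+1}{d+1}.
\end{equation}
Let $\mathfrak a$ be the ideal generated by the ideal of $Y$ and by the $\partial^\alpha f$ with $f\in\mathcal W$ and $|\alpha|\leq L$. It is generated in degree $O(L)$. By the Leibniz rule, every $g\in\mathfrak a$ satisfies $\partial^\alpha g(z)=0$ for $z\in\Omega$ and $|\alpha|\leq L$.

We claim that each $z\in\Omega$ is an isolated zero of $\mathfrak a$. Otherwise $\mathfrak a$ vanishes on an irreducible curve through $z$, and this curve is not horizontal. Let $w\mapsto y(w)$ be a local parametrization of the curve at a general point. Then
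$$
\Psi(w,u)=\Phi_{y(w)}(u)
$$
is an immersion at the origin of $\CC^{d+1}$. By \eqref{eq:flow}, the function $f\circ\Psi$ vanishes to order greater than $L$ at the origin for every $f\in\mathcal W$. On the other hand, some $d+1$ of the functions $X_l-X_l(y(0))$ pull back under $\Psi$ to a system of local coordinates. A nonzero polynomial of degree at most $L$ in these functions pulls back to a function vanishing to order at most $L$. So $\mathcal W$ meets trivially a subspace of dimension $\binom{L+d+1}{d+1}$. This contradicts \eqref{eq:codim} and proves the claim.

Since the maps $\Phi_z$ are immersions centered at distinct points, the ring homomorphism
$$
\CC[X]\to\prod_{z\in\Omega}\CC[[u]]/(u)^{L+1},\qquad f\mapsto(f\circ\Phi_z)_z,
$$
is surjective. It factors through $\prod_z(\CC[X]/\mathfrak a)_z$, and Lemma \ref{lem:regularity} concludes the proof.
\end{proof}

\subsection{Algebraic points on plaques}

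Let $\mathcal C\subset Y(\CC)$ be compact. Choose $\delta>0$ so small that the maps $\Phi_y$, for $y\in\mathcal C$, are holomorphic and uniformly bounded on a neighbourhood of the polydisc $\max|u_i|\leq4\delta$. A \emph{plaque} is a set of the form
$$
\{\Phi_y(u),\ \max|u_i|\leq\delta\},\qquad y\in\mathcal C.
$$
The height of a point of $Y(\Qbar)$ is the absolute logarithmic Weil height of its coordinates in $\A^M$.

\begin{prop}\label{prop:criterion}
There is a constant $c_2$, depending only on $k$, $Y$, the $\partial_i$, $\mathcal C$ and $\delta$, with the following property. Let $\Omega\subset Y(\Qbar)$ be a set of $s\geq2$ free points of height at most $h$, stable under $\Gal(\Qbar/k)$. If $s'$ points of $\Omega$ are covered by $p$ plaques, then
$$
s'\,(s'/p)^{1/d}\leq c_2\,s\,(h+\log s).
$$
\end{prop}

\begin{proof}
The implied constants in this proof depend on the same data as $c_2$. Put
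$$
L=2^d(d+1)s,\qquad E=\binom{L+d}{d},\qquad D=sE,
$$
so that $\log D=O(\log L)$. By Lemma \ref{lem:interpolation} there are monomials $f_1,\dots,f_D$ of degree at most $c_1L$ such that
$$
\Delta=\det\bigl(\partial^\alpha f_l(z)\bigr)\neq0,
$$
where the rows are indexed by the pairs $(z,\alpha)$ with $z\in\Omega$ and $|\alpha|\leq L$. The Galois group permutes the rows, so $\Delta^2\in k^\times$.

\textbf{Part 1.} We first bound $\Delta$ at every place. For each place $v$ of $k$ fix an absolute value $|\cdot|_v$ on $\Qbar$ which lies over $v$ and restricts to a standard absolute value of $\Q$. For the place $v_0$ given by $k\subset\CC$, take the absolute value of $\CC$. Put $\|z\|_v=\max(1,|z_1|_v,\dots,|z_M|_v)$.

Let $q\geq1$ be a common denominator of the coefficients of the lifted derivations. The polynomial $\partial^\alpha f_l$ has degree $O(L)$, and its coefficients become integral after multiplication by $q^L$. At an archimedean place, the sum of their absolute values is at most $L^{O(L)}$. Put $\gamma_v=\log L$ if $v$ is archimedean and $\gamma_v=-\log|q|_v$ otherwise. Then
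\begin{equation}\label{eq:entry}
\log|\partial^\alpha f_l(z)|_v\leq O(L)\,(\log\|z\|_v+\gamma_v).
\end{equation}
Expanding the determinant, we obtain
\begin{equation}\label{eq:trivial}
\log|\Delta|_v\leq O(LE)\,H_v,\qquad\text{where}\quad H_v=\sum_{z\in\Omega}(\log\|z\|_v+\gamma_v).
\end{equation}

\textbf{Part 2.} We improve this bound at $v_0$. Divide the $s'$ points into at most $p$ groups of sizes $s_i$, each contained in a plaque. Consider the $D_i=s_iE$ rows which belong to the $i$-th group, and let $y$ be the center of its plaque. By Cauchy's inequalities,
$$
f_l(\Phi_y(u))=\sum_{\beta\in\N^d}c_{\beta l}\Bigl(\frac{u}{4\delta}\Bigr)^\beta\qquad\text{with}\quad|c_{\beta l}|\leq e^{O(L)}.
$$
If $z=\Phi_y(u_z)$ with $u_z$ in the polydisc of radius $\delta$, the row $(z,\alpha)$ is $\sum_\beta e_{z\alpha\beta}(c_{\beta l})_l$, where $e_{z\alpha\beta}$ is the $\alpha$-th derivative of $(u/4\delta)^\beta$ at $u_z$. Cauchy's inequalities on the polydisc of radius $\delta$ about $u_z$ give
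$$
|e_{z\alpha\beta}|\leq\alpha!\,\delta^{-|\alpha|}\,2^{-|\beta|}.
$$
Expand a $D_i\times D_i$ minor of these rows by multilinearity. The terms in which two rows carry the same index $\beta$ vanish. So the minor is bounded by
$$
e^{O(D_iL\log L)}\sum2^{-(|\beta_1|+\dots+|\beta_{D_i}|)},
$$
the sum being over tuples of distinct indices.

For $\vartheta\geq0$, at most $(\vartheta+1)^d$ indices satisfy $|\beta|\leq\vartheta$. Hence, in each tuple, at least half of the indices satisfy $|\beta|\geq(D_i/2)^{1/d}-1$. Since $E\geq(L/d)^d$, we get
$$
|\beta_1|+\dots+|\beta_{D_i}|\geq\mu_i:=\frac{D_i}{2}\Bigl(\frac{Ls_i^{1/d}}{2d}-1\Bigr).
$$
The sum above is therefore at most $2^{-\mu_i/2}\bigl(\sum_\beta2^{-|\beta|/2}\bigr)^{D_i}$. We now take the Laplace expansion of $\Delta$ along these blocks of rows, and we use \eqref{eq:entry} for the remaining rows. With $c=(\log2)/(8d)$, this yields
\begin{equation}\label{eq:small}
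\log|\Delta|_{v_0}\leq-cLE\sum_is_i^{1+1/d}+O(LE)\,H_{v_0}.
\end{equation}

Finally, let $n_v=[k_v:\Q_v]/[k:\Q]$. Since $\Omega$ is Galois stable, $\sum_vn_v\sum_z\log\|z\|_v$ is the sum of the heights of its points. Thus $\sum_vn_vH_v=O\bigl(s(h+\log s)\bigr)$. The product formula for $\Delta^2$, together with \eqref{eq:trivial} and \eqref{eq:small}, gives
$$
\sum_is_i^{1+1/d}=O\bigl(s(h+\log s)\bigr).
$$
By H\"older's inequality, the left hand side is at least $s'(s'/p)^{1/d}$.
\end{proof}

\section{Orthogonal Shimura varieties}\label{sec:shimura}

\subsection{The flat bundle}\label{ss:flat}

Let $F\subset\R$ be a totally real number field and let $\Sigma$ be a set of real embeddings of $F$ containing the inclusion $\sigma_0$. Let $V$ be a quadratic space over $F$ of odd dimension $N\geq5$, with signature $(N-2,2)$ at the embeddings in $\Sigma$ and $(N,0)$ at the others. We put
$$
G=\Res_{F/\Q}\SO(V)\qquad\text{and}\qquad V_\CC=V\otimes_{F,\sigma_0}\CC,
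$$
and we use the second notation for subspaces of $V$ as well.

Let $\cD$ be the set of families $x=(x_\sigma)_{\sigma\in\Sigma}$, where $x_\sigma=\CC\omega$ is an isotropic line of $V\otimes_\sigma\CC$ with $\pair{\omega}{\bar\omega}<0$. Each $x$ defines a polarizable Hodge structure of weight zero on the $\Q$-vector space $V$, compatible with $F$. Its part of type $(1,-1)$ is $\bigoplus x_\sigma$, and its part of type $(0,0)$ is the orthogonal complement of the $x_\sigma$ and their conjugates. The pair $(G,\cD)$ is a Shimura datum. For a neat compact open subgroup $K\subset G(\A_f)$ we consider
$$
S_K=G(\Q)\backslash\cD\times G(\A_f)/K\qquad\text{and}\qquad Y_K=G(\Q)\backslash\cD\times V_\CC\times G(\A_f)/K.
$$
Then $Y_K$ is a flat vector bundle over $S_K$. Its horizontal leaves are obtained by letting $x$ vary in $[x,\xi,g]$. It carries a bilinear form and the Hodge line bundle $\{[x,\xi,g],\ \xi\in x_{\sigma_0}\}$. We use the theory of canonical models of automorphic vector bundles in the following form (see \cite{Har85} and \cite[Chapter III, \S\S4--5]{Mil90}).

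\begin{thm}[Harris, Milne]\label{thm:models}
There is a number field $k\subset\CC$ such that, for all neat $K$, the variety $S_K$ and the bundle $Y_K$, with its connection, its bilinear form and its Hodge line bundle, have models over $k$. For $g_0\in G(\A_f)$ with $g_0^{-1}K'g_0\subset K$, the finite \'etale map $Y_{K'}\to Y_K$ given by $[x,\xi,g]\mapsto[x,\xi,gg_0]$ is defined over $k$.
\end{thm}

We say that $x\in\cD$ is \emph{algebraic} if $[x,1]\in S_K(\Qbar)$. In that case
$$
V_{\mathrm{dR}}(x)=\{\xi\in V_\CC,\ [x,\xi,1]\in Y_K(\Qbar)\}
$$
is a $\Qbar$-structure on $V_\CC$, on which the bilinear form takes algebraic values. These notions do not depend on $K$. If $\xi\in V_{\mathrm{dR}}(x)$, all the points $[x,\xi,g]$ are defined over $\Qbar$.

Let $d=\dim S_K$. We cover $S_K$ by finitely many affine open subsets $S_i$ over $k$, each of which trivializes the vector bundle $Y_K$ and has an \'etale map to $\A^d$. We call the preimages $Y_i\simeq S_i\times\A^N$ the \emph{charts}, and we fix closed embeddings of the $S_i$, hence of the $Y_i$, in affine spaces. The horizontal lifts of the coordinate vector fields are $d$ commuting derivations of $k[Y_i]$. So each chart is in the situation of Section \ref{sec:foliations}.

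\subsection{Hodge substructures}\label{ss:hodge}

Fix $x\in\cD$. By a \emph{Hodge substructure} of $V$ we always mean one which is an $F$-subspace. It is nondegenerate, and its orthogonal complement is again a Hodge substructure. Let $A\subset V$ be the subspace of vectors of type $(0,0)$, that is, of vectors orthogonal to all the $x_\sigma$. It is totally positive definite. We decompose
\begin{equation}\label{eq:decomp}
T:=A^\perp=T_1\oplus\dots\oplus T_r
\end{equation}
into orthogonal simple Hodge substructures. Each line $x_\sigma$ lies in exactly one of the spaces $T_i\otimes_\sigma\CC$, and each $i$ occurs for some $\sigma$. Hence the $T_i$ are pairwise nonisomorphic over $F$. Every Hodge substructure is therefore the sum of some of the $T_i$ and of a subspace of $A$.

\begin{lemma}\label{lem:projection}
Assume that $x$ is algebraic. The orthogonal projection onto any Hodge substructure preserves $V_{\mathrm{dR}}(x)$, and $A\subset V_{\mathrm{dR}}(x)$.
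\end{lemma}

\begin{proof}
Let $\mathrm{pr}$ be the projection. Since $N$ is odd, one of the isometries $\pm(2\,\mathrm{pr}-1)$ is an element $\alpha$ of $G(\Q)$, and it fixes $x$. For $\xi\in V_{\mathrm{dR}}(x)$, the point $[x,\alpha\xi,1]=[x,\xi,\alpha^{-1}]$ is defined over $\Qbar$. This proves the first assertion. Applied to the line $Fe$, with $0\neq e\in A$, it shows that $\lambda e\in V_{\mathrm{dR}}(x)$ for some $\lambda\in\CC^\times$. As $\lambda^2\pair ee$ is algebraic, so is $\lambda$.
\end{proof}

We say that $\xi\in V_\CC$ \emph{generates} $U$ if $U$ is the smallest Hodge substructure with $\xi\in U_\CC$. We also recall the theorem of the fixed part \cite[Theorem 7.22]{Sch73}: in a polarizable variation of Hodge structure with an integral lattice, over a smooth quasi-projective variety, the monodromy invariants form a constant subvariation.

\begin{lemma}\label{lem:free}
If $\xi\in V_\CC$ generates a Hodge substructure containing $T$, then for every $g\in G(\A_f)$ the point $[x,\xi,g]$ lies on no horizontal algebraic curve of $Y_K$.
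\end{lemma}

\begin{proof}
Suppose that there is such a curve, and pull back the variation $V$ to its normalization. The curve itself defines a flat section with value $\xi$ above $[x,\xi,g]$. The monodromy invariants form a Hodge substructure $H$ at $x$, and $\xi\in H_\CC$. Hence $T\subset H$, so that $x_\sigma\subset H\otimes_\sigma\CC$ for all $\sigma$. As the variation $H$ is constant, the lines $x_\sigma$ do not move along the curve. The curve is therefore contained in a fibre of $Y_K\to S_K$, which is impossible for a horizontal curve.
\end{proof}

\subsection{Hecke orbits}

Let $x$ be algebraic and let $\xi\in V_{\mathrm{dR}}(x)$. We enlarge $k$ so that $[x,\xi,1]\in Y_K(k)$. For $a\in G(\A_f)$ and $j\geq1$ we put
\begin{equation}\label{eq:orbit}
\Omega_j=\{[x,\xi,g],\ g\in Ka^jK/K\}\subset Y_K(\Qbar).
\end{equation}

\begin{lemma}\label{lem:heights}
The set $\Omega_j$ is stable under $\Gal(\Qbar/k)$. In any chart containing it, a point of $\Omega_j$ has height $O(j^2)$.
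\end{lemma}

\begin{proof}
For $g_0\in G(\A_f)$ put $K'=K\cap g_0Kg_0^{-1}$. Let $p_1,p_2:Y_{K'}\to Y_K$ be given by right multiplication by $1$ and by $g_0$; we use the same letters for the maps $S_{K'}\to S_K$. For $g_0=a^j$ we have $\Omega_j=p_2(p_1^{-1}[x,\xi,1])$, which proves the first assertion.

Now take $g_0=a$. Since $N\geq5$, the Baily--Borel compactification of $S_K$ is the projective spectrum of its ring of pluricanonical forms \cite[\S10]{BB66}. It is thus defined over $k$, and a power of the canonical bundle extends to an ample line bundle on it. Let $h_S\geq1$ be an associated Weil height. The \'etale maps $p_1$ and $p_2$ extend to the compactifications, and both pull this bundle back to the same ample bundle. Therefore
\begin{equation}\label{eq:base}
h_S(p_2y)\leq h_S(p_1y)+O(1)\qquad\text{for }y\in S_{K'}(\Qbar).
\end{equation}

Recall that the values of a fixed regular function on an open subset of a projective variety have height bounded by a constant times any ample height which is at least one. For $z\in Y_i=S_i\times\A^N$, let $h_i(z)$ be the height of its component in $\A^N$, and let $h_S(z)$ be the height of its image in $S_K$. Over $p_1^{-1}S_i\cap p_2^{-1}S_{i'}$, the isomorphism $p_1^*Y_K\simeq Y_{K'}\simeq p_2^*Y_K$ is given by a matrix of regular functions. So, for $z\in Y_{K'}(\Qbar)$ lying over this open set,
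\begin{equation}\label{eq:fibre}
h_{i'}(p_2z)\leq h_i(p_1z)+O(h_S(p_1z)).
\end{equation}

A point of $\Omega_j$ has the form $z_j$, where $z_l=[x,\xi,\kappa a^l]$ and $\kappa\in K$. We have $z_0=[x,\xi,1]$, and $z_l$, $z_{l+1}$ are the images of a single point of $Y_{K'}$ under $p_1$, $p_2$. By \eqref{eq:base} we get $h_S(z_l)=O(l+1)$. Then \eqref{eq:fibre} gives $h_i(z_j)=O(j^2)$, while the component of $z_j$ in $S_i$ has height $O(j)$.
\end{proof}

\section{Main results and proofs}\label{sec:main}

We keep the notation of Section \ref{sec:shimura}, and we begin with the transcendence statement from which Theorem \ref{thm:general} will follow.

\begin{prop}\label{prop:pairing}
Let $x\in\cD$ be algebraic and assume that $N>2\dim T+2$. Let $\gamma\in V$ be orthogonal to none of the lines $x_\sigma$. Then $\pair\xi\gamma$ is transcendental for every $\xi\in V_{\mathrm{dR}}(x)$ which does not lie in $A_\CC$.
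\end{prop}

\begin{proof}
Assume that $\pair\xi\gamma$ is algebraic. We reach a contradiction in four parts.

\textbf{Part 1.} \emph{A rational hyperplane.} Let $\xi_i$ and $\gamma_i$ be the projections of $\xi$ and $\gamma$ to the summands $T_i$ of \eqref{eq:decomp}. All the $\gamma_i$ are nonzero, and so is at least one $\xi_i$. By Lemma \ref{lem:projection}, the $\xi_i$ lie in $V_{\mathrm{dR}}(x)$ and the number $c=\sum_i\pair{\xi_i}{\gamma_i}$ is algebraic.

For each $i$ with $\xi_i=0$, replace $\gamma_i$ by $0$ and $\xi_i$ by a nonzero vector of $T_{i,\CC}\cap V_{\mathrm{dR}}(x)$. This does not change $c$. Choose a nonzero $e\in A$, and define $U$ and new vectors $\xi$, $\gamma$ by
$$
\begin{array}{llll}
U=T, & \xi=\sum_i\xi_i, & \gamma=\sum_i\gamma_i, & \text{if }c=0,\\[3pt]
U=T\oplus Fe,\quad & \xi=\sum_i\xi_i-c\,e/\pair ee,\quad & \gamma=\sum_i\gamma_i+e,\quad & \text{if }c\neq0.
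\end{array}
$$
In both cases $\xi\in V_{\mathrm{dR}}(x)$ generates $U$, the vector $\gamma\in U$ is nonzero, and $\pair\xi\gamma=0$. Hence $\xi\in W_\CC$ for the hyperplane $W=U\cap\gamma^\perp$ of $U$. We put $n=\dim U$, so that $N>2n$.

Let $I\subset J$ be the pointwise stabilizers of $U$ and of $W$ in $G$. Since $U^\perp\subset A$, the group $I(\R)$ is compact. The group $J$ fixes $\xi$. It is the restriction of scalars of $\SO(W^\perp)$ if $\pair\gamma\gamma\neq0$, and of $\SO(U^\perp)\ltimes U^\perp$ otherwise. In both cases it is connected and has no nontrivial character. By \cite[Theorem 5.8]{Bor63}, the quotients $J(\Q)\backslash J(\A)$ and $G(\Q)\backslash G(\A)$ therefore have finite invariant measure.

\textbf{Part 2.} \emph{Many distinct points.} Fix a neat $K$, and a lattice in $V$ which is the sum of a lattice in $U$ and a lattice in $U^\perp$. Choose a prime $\mathfrak l$ of $F$, with $F_{\mathfrak l}=\Q_\ell$ and $\ell$ odd, such that the completion $\Lambda$ of this lattice is unimodular and $K=\SO(\Lambda)\times K^{\mathfrak l}$. All but finitely many primes of degree one have these properties. We use the notation of Section \ref{sec:groups} for $\Lambda$, and we regard $\cG$ as a subgroup of $G(\A_f)$. Let $a$ be the element \eqref{eq:a} and let $\Omega_j$ be the set \eqref{eq:orbit}. From now on, implied constants are independent of $j$.

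Let $\Xi_j\subset\cK_U$ be a set of representatives for $\cK_U/(\cG_U\cap a^j\cK a^{-j})$. By Lemma \ref{lem:cosets},
\begin{equation}\label{eq:counts}
|\Xi_j|\gg\ell^{j\nu(n)}\qquad\text{and}\qquad|\Omega_j|\leq|Ka^jK/K|\ll\ell^{j\nu(n)}.
\end{equation}
We claim that the points $z_\kappa=[x,\xi,\kappa a^j]$ of $\Omega_j$, for $\kappa\in\Xi_j$, are distinct. If $z_\kappa=z_{\kappa'}$, there is $\alpha\in G(\Q)$ with
$$
\alpha x=x,\qquad\alpha\xi=\xi,\qquad\alpha\kappa a^jK=\kappa'a^jK.
$$
The kernel of $\alpha-1$ is a Hodge substructure whose complexification contains $\xi$. So it contains $U$, and $\alpha\in I(\Q)$. Away from $\mathfrak l$, the element $\alpha$ lies in $K^{\mathfrak l}$. At $\mathfrak l$, we have $\kappa'^{-1}\alpha\kappa\in\cG_U\cap a^j\cK a^{-j}$, and this group is contained in $\cK$ by Lemma \ref{lem:cosets}. Thus $\alpha$ lies in $I(\Q)\cap K$. This group is finite because $I(\R)$ is compact, and hence trivial because $K$ is neat. It follows that $\kappa=\kappa'$.

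\textbf{Part 3.} \emph{Half of the points stay in a compact set.} Let $\cX=G(\Q)\backslash G(\A)/K$, with the finite measure induced by a Haar measure of $G(\A)$. Consider the continuous map
$$
\varpi:\cX\to Y_K(\CC),\qquad(g_\infty,g)\mapsto[g_\infty x,g_\infty\xi,g].
$$
For $g\in G(\A_f)$ let $y_g\in\cX$ be the class of $(1,g)$. Then $\varpi(y_{\kappa a^j})=z_\kappa$.

Choose a compact neighbourhood $\cB_0$ of $1$ in $G(\R)$ such that $\cB_0\times K$ injects into $G(\Q)\backslash G(\A)$. Let $\cX_1\subset\cX$ be compact and put $\cX_0=\cX_1\cB_0^{-1}$. If $y_g\notin\cX_0$, then $y_g\cB_0$ does not meet $\cX_1$. Right translation by $a^j$ preserves the measure of $G(\Q)\backslash G(\A)$, so
$$
\vol\{(\beta,\kappa)\in\cB_0\times K,\ y_{\kappa a^j}\beta\notin\cX_1\}\leq\vol(\cX\setminus\cX_1).
$$
The map $\kappa\mapsto\kappa a^jK$ sends the Haar measure of $K$ to a uniform measure on $Ka^jK/K$. Hence the proportion of the cosets $gK\subset Ka^jK$ for which $y_g\notin\cX_0$ is at most
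$$
\vol(\cX\setminus\cX_1)/\vol(\cB_0\times K).
$$
This bound is independent of $j$, and it is as small as we wish when $\cX_1$ is large. In view of \eqref{eq:counts}, we can fix the compact set $\cX_0$ so that, for every $j$, the set
$$
\Xi_j'=\{\kappa\in\Xi_j,\ y_{\kappa a^j}\in\cX_0\}
$$
contains at least half of the elements of $\Xi_j$.

\textbf{Part 4.} \emph{Few plaques.} Cover $\varpi(\cX_0)$ by compact subsets $\mathcal C_i\subset Y_i(\CC)$ of the charts, and choose $\delta$ so that plaques are defined for every $(Y_i,\mathcal C_i)$. Since $J(\R)$ fixes $\xi$, the map $\beta\mapsto\varpi(y\beta)$ is horizontal on $J(\R)$ for each $y\in\cX$. The group $J(\R)$ acts locally freely on $\cX$, and $\cX_0$ is compact. So there is a compact neighbourhood $\cB$ of $1$ in $J(\R)$ such that, for every $y\in\cX_0$,
\begin{itemize}
\item the map $\beta\mapsto y\beta$ is injective on $\cB$, and
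\item the set $\varpi(y\cB\cB^{-1})$ is contained in a plaque of one of the charts.
\end{itemize}

Put $K_j=J(\A_f)\cap a^jKa^{-j}$ and consider
$$
\mathcal Z_j=J(\Q)\backslash J(\R)\times J(\A_f)/K_j,
$$
with the measure which is locally a fixed Haar measure of $J(\R)$. Only the factor of $K_j$ at $\mathfrak l$ depends on $j$. By Lemma \ref{lem:volume}, applied to $W$,
\begin{equation}\label{eq:Z}
\vol(\mathcal Z_j)=\frac{\vol(J(\Q)\backslash J(\A))}{\vol(K_j)}\ll\ell^{j\nu(n-1)}.
\end{equation}
Right multiplication by $a^j$ defines a $J(\R)$-equivariant map $\mathcal Z_j\to\cX$. For $\kappa\in\Xi'_j$, let $w_\kappa\in\mathcal Z_j$ be the class of $(1,\kappa)$; this makes sense because $I\subset J$. Its image is $y_{\kappa a^j}\in\cX_0$. By the first property of $\cB$, the set $w_\kappa\cB$ has measure $\vol(\cB)$.

Choose a maximal family of pairwise disjoint sets among the $w_\kappa\cB$. By \eqref{eq:Z} it has $O(\ell^{j\nu(n-1)})$ members. By maximality, each $w_\kappa$ lies in $w_{\kappa'}\cB\cB^{-1}$ for some member $w_{\kappa'}\cB$ of the family. By the second property of $\cB$, the points $z_\kappa$ with $\kappa\in\Xi_j'$ are therefore covered by $O(\ell^{j\nu(n-1)})$ plaques.

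There are finitely many charts. So, for each $j$, there is a chart $Y_i$ in which $s'$ points of $\Omega=\Omega_j\cap Y_i$ are covered by $p$ plaques, where
$$
s'\gg\ell^{j\nu(n)}\gg|\Omega|\qquad\text{and}\qquad p\ll\ell^{j\nu(n-1)}.
$$
By Lemmas \ref{lem:free} and \ref{lem:heights}, the set $\Omega$ is Galois stable and consists of free points of height $O(j^2)$. For large $j$, Proposition \ref{prop:criterion} and \eqref{eq:gap} give
$$
\ell^{j(N-2n)/d}\ll j^2.
$$
Since $N>2n$, this fails when $j$ tends to infinity.
\end{proof}

We now return to the setting of Theorem \ref{thm:general}. Let $(\rho,f)$ be a quaternionic period map on $Z$. Choose $\varepsilon\in F$ which is negative at the embeddings in $\Sigma$ and positive at the others. We endow $B$ with the form $\pair{\beta}{\beta'}=\varepsilon\,\mathrm{trd}(\beta\beta'^\iota)$, where $\iota$ is the canonical involution, and we take the orthogonal sum
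$$
V=B\oplus F^7,
$$
where $F^7$ carries the standard positive form. This space is of the kind considered in Section \ref{sec:shimura}, with $N=11$. For $\tau,\tau'\in\CC$ we put
$$
\omega(\tau,\tau')=\begin{pmatrix}\tau&-\tau\tau'\\1&-\tau'\end{pmatrix}=\begin{pmatrix}\tau\\1\end{pmatrix}\begin{pmatrix}1&-\tau'\end{pmatrix}.
$$
In $B\otimes_\sigma\CC=\mathrm M_2(\CC)$, for $\sigma\in\Sigma$, a direct computation gives
\begin{align}
\pair{\omega(\tau_1,\tau_1')}{\omega(\tau_2,\tau_2')}&=\sigma(\varepsilon)(\tau_1-\tau_2)(\tau_1'-\tau_2'),\label{eq:omega1}\\
\pair{\omega(\tau,\tau')}{\beta}&=\sigma(\varepsilon)\bigl(\tau(\beta_{21}\tau'+\beta_{22})-(\beta_{11}\tau'+\beta_{12})\bigr).\label{eq:omega2}
\end{align}
By \eqref{eq:omega1}, the vector $\omega=\omega(\tau,\tau')$ is isotropic, and $\pair{\omega}{\bar\omega}<0$ when $\Ima\tau>0>\Ima\tau'$. By \eqref{eq:omega2}, an invertible $\beta$ is orthogonal to $\omega(\tau,\tau')$ exactly when $\beta\tau'=\tau$.

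Let $\overline Z$ be the complex conjugate of $Z$. It is again defined over $\Qbar$, and $\overline Z(\CC)$ is the manifold $Z(\CC)$ with the opposite complex structure. The formula
$$
x_\sigma(z,z')=\CC\,\omega\bigl(f_\sigma(z),\overline{f_\sigma(z')}\bigr)
$$
defines a holomorphic map from the universal covering of $(Z\times\overline Z)(\CC)$ to $\cD$. It is equivariant when a pair $(g,g')$ of elements of $\pi_1(Z(\CC))$ acts on $B$ by $\beta\mapsto\rho(g)\beta\rho(g')^{-1}$ and acts trivially on $F^7$. This action preserves a lattice. Hence, after replacing $Z$ by a connected finite \'etale covering, we may assume that it takes values in $G(\Q)\cap K$ for a neat $K$.

The covering is defined over $\Qbar$, and this replacement does not affect the statement of Theorem \ref{thm:general}. The hypothesis that $\rho$ is irreducible is preserved as well, because $f_0$ is not constant. Indeed, an irreducible subgroup of $\mathrm{SL}_2(\R)$ which has a reducible subgroup of finite index is virtually abelian. The algebraic monodromy group of a polarizable integral variation of Hodge structure has semisimple identity component (Deligne \cite[Corollaire 4.2.9]{Del71}, together with \cite{Sch73}). So the monodromy of $V$ would be finite, and $f_0$ would be constant by the theorem of the fixed part.

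We obtain a holomorphic map
$$
\psi:(Z\times\overline Z)(\CC)\to S_K(\CC),\qquad(z,z')\mapsto[x(z,z'),1].
$$

\begin{lemma}\label{lem:rigid}
The map $\psi$ is a morphism of varieties defined over $\Qbar$.
\end{lemma}

\begin{proof}
By Borel's theorem \cite{Bor72}, a holomorphic map from a smooth quasi-projective variety to $S_K$ is algebraic. So $\psi$ is a morphism over $\CC$.

Let us check that $x$ is the only equivariant holomorphic map to $\cD$. Let $x'$ be another one. Both define variations of Hodge structure on the local system $V$. Since $\rho$ is irreducible, the monodromy acts absolutely irreducibly on $B$, and the space of its invariants in $V$ is $F^7$. By the theorem of the fixed part, $F^7$ is a Hodge substructure for $x'$. It is of type $(0,0)$, since it is totally positive definite. So $x$ and $x'$ define two variations $B_x$ and $B_{x'}$ on $B$. The monodromy invariants of $\Hom_F(B_x,B_{x'})$ form the line $F\cdot\mathrm{id}$, which is then a Hodge structure of weight zero. As $F$ is totally real, this line is of type $(0,0)$. Hence the identity is a morphism of Hodge structures, and $x=x'$.

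Now spread $\psi$ out to a family of morphisms $Z\times\overline Z\to S_K$, defined over $\Qbar$ and parametrized by a smooth connected variety. The members of the family which are close to $\psi$ are homotopic to it, so they lift to equivariant maps for the same action, and they are equal to $\psi$. The family is therefore constant, and $\psi$ is equal to its member at a $\Qbar$-point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Fix a lift $\widetilde P\in\widetilde Z$ of $P$. Put $\tau=(\tau_\sigma)=f(\widetilde P)$ and $x=x(\widetilde P,\widetilde P)$. The point $(P,\overline P)$ of $Z\times\overline Z$ is defined over $\Qbar$, so $x$ is algebraic by Lemma \ref{lem:rigid}. We have $T\subset B$, and hence $N=11>2\dim T+2$. By \eqref{eq:omega2}, the vector $\gamma=1\in B$ is orthogonal to none of the lines $x_\sigma$. Thus Proposition \ref{prop:pairing} applies.

Let $\bar\partial$ be the conjugate of $\partial$, a vector field on an open subset of $\overline Z$. We let $\partial$ and $\bar\partial$ act on sections of $\psi^*Y_K$ through the connection. Near $(\widetilde P,\widetilde P)$ consider the section
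$$
\eta(z,z')=\frac{\omega\bigl(f_0(z),\overline{f_0(z')}\bigr)}{\sqrt{\partial f_0(z)\,\overline{\partial f_0(z')}}}
$$
of the Hodge line bundle, the square root being positive on the diagonal. Any section of this line bundle is orthogonal to itself and to its first derivatives. Using \eqref{eq:omega1} we find
\begin{equation}\label{eq:KS}
\pair{\partial\eta}{\bar\partial\eta}=-\varepsilon.
\end{equation}
Write $\eta=u\eta_0$, where $\eta_0$ is a local generator of the Hodge line bundle defined over $\Qbar$. Then $u^2\pair{\partial\eta_0}{\bar\partial\eta_0}=-\varepsilon$. So $u^2$ is a rational function defined over $\Qbar$ and invertible at $(P,\overline P)$. It follows that $u$ and $\partial u$ take algebraic values there. Hence the values $\xi_0$ and $\xi_1$ of $\eta$ and $\partial\eta$ at $(\widetilde P,\widetilde P)$ lie in $V_{\mathrm{dR}}(x)$. They are linearly independent by \eqref{eq:KS}. They span the plane
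$$
\Pi=\bigl\{v\begin{pmatrix}1&-\bar\tau_{\sigma_0}\end{pmatrix},\ v\in\CC^2\bigr\}\subset B_\CC,
$$
which is totally isotropic.

By \eqref{eq:omega2}, the restriction of $\pair\eta1$ to the diagonal is $i\varepsilon R$. The function $\pair\eta1$ is holomorphic in $z$ and antiholomorphic in $z'$, so differentiation in $z$ gives
\begin{equation}\label{eq:periods}
\pair{\xi_0}{1}=i\varepsilon R(P)\qquad\text{and}\qquad\pair{\xi_1}{1}=i\varepsilon\,\partial R(P).
\end{equation}

(1) The vector $\xi_0$ spans $x_{\sigma_0}\subset T_\CC$, so it does not lie in $A_\CC$. By Proposition \ref{prop:pairing} and \eqref{eq:periods}, the number $R(P)$ is transcendental.

(2) Suppose that $1$, $R(P)$ and $\partial R(P)$ are linearly dependent over $\Qbar$. By \eqref{eq:periods}, there is a nonzero $\xi\in\Pi\cap V_{\mathrm{dR}}(x)$ such that $\pair\xi1$ is algebraic. By Proposition \ref{prop:pairing} we have $\xi\in(A\cap B)_\CC$. Since $\xi$ is isotropic and $A$ is definite, the space $A\cap B$ has dimension at least two. Let $\beta$ and $\beta'$ be independent elements of it. They are invertible, because their norms are not zero. By \eqref{eq:omega2}, both send $\bar\tau_\sigma$ to $\tau_\sigma$ for every $\sigma\in\Sigma$. Then $\beta'\beta^{-1}\in B^\times\setminus F^\times$ fixes $\tau$, and $P$ is a CM point.

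(3) Suppose that $\beta\in B^\times\setminus F^\times$ fixes $\tau$, and let $H=F+F\beta$. For $\sigma\in\Sigma$, the image and the kernel of $\omega(\tau_\sigma,\bar\tau_\sigma)$ are the two eigenlines of $\beta$. So this matrix lies in $H\otimes_\sigma\CC$. Thus $H$ is a Hodge substructure and $\xi_0\in H_\CC$. Put $\lambda=\partial R(P)/R(P)$. By \eqref{eq:periods}, the vector $\xi_1-\lambda\xi_0\in\Pi$ has trace zero. It is therefore a multiple of $\omega(\bar\tau_{\sigma_0},\bar\tau_{\sigma_0})$, which is orthogonal to $H$ by \eqref{eq:omega2}. So $\lambda\xi_0$ is the orthogonal projection of $\xi_1$ to $H_\CC$. By Lemma \ref{lem:projection} it lies in $V_{\mathrm{dR}}(x)$, and $\lambda$ is algebraic.
\end{proof}

\section{Covering radius and Kobayashi metric}\label{sec:applications}

It remains to express the invariants of Definition \ref{def:radius} in terms of a period map.

\begin{proof}[Proof of Theorems \ref{thm:radius} and \ref{thm:second}]
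Let $\Gamma'$ and $f$ be as in Definition \ref{def:modemb}. The finite \'etale covering $Z=\Gamma'\backslash\HH$ of $C$ is defined over $\Qbar$. Replacing $C$ by $Z$, and $P$ by a point above it, changes neither $R$ nor $b$. The inclusion $\Gamma'\subset\cO^1$ and the map $f$ form a quaternionic period map on $Z$, since a lattice acts irreducibly on $\CC^2$. We apply Theorem \ref{thm:general} with $\partial=d/dt$.

As $f_0$ is the identity, the function $R$ of that theorem is $2/\|\partial\|$, where $\|\partial\|$ is the hyperbolic length. Put $R_0=R(C,P,t)$. The hyperbolic metric of the disc of radius $R_0$ is $2R_0|dz|/(R_0^2-|z|^2)$, and $\varphi$ is a local isometry. Therefore
$$
R(\varphi(z))=\bigl|(t\circ\varphi)'(z)\bigr|\,\frac{R_0^2-|z|^2}{R_0}.
$$
Since $(t\circ\varphi)'(z)=1+2bz+\cdots$, we obtain
$$
R(P)=R_0\qquad\text{and}\qquad\partial R(P)=bR_0.
$$
Theorem \ref{thm:radius} is now assertion (1) of Theorem \ref{thm:general}. Theorem \ref{thm:second} follows from assertions (2) and (3) on dividing by $R_0$.
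\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:curves}]
A Galois covering of $\mathbb P^1$ of genus at least two, branched over three points, is uniformized by a subgroup of finite index of the triangle group attached to its ramification indices. This group admits a modular embedding by \cite{CW90}. The curve $\mathbb P^1\setminus\{0,1,\infty\}$ is uniformized by the arithmetic group $\Gamma(2)$. Theorem \ref{thm:radius} applies in both cases. By Belyi's theorem, every curve over $\Qbar$ has a dense open subset which is a finite \'etale covering of $\mathbb P^1\setminus\{0,1,\infty\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:kobayashi}]
The Kobayashi metric of $Z(\CC)$ is induced by that of $\HH^\Sigma$. So the length of a tangent vector $v$ is
$$
\max_{\sigma\in\Sigma}\frac{|d\tau_\sigma(v)|}{2\Ima\tau_\sigma}.
$$
Let $v\neq0$ be defined over $\Qbar$, with base point $P$. Identify $F$ with a subfield of $\R$ by an embedding at which the maximum is attained, and extend $v$ to a vector field $\partial$ defined over $\Qbar$ near $P$. The identity of $\HH^\Sigma$ is a quaternionic period map on $Z$, and the length of $v$ is $1/R(P)$. It is transcendental by Theorem \ref{thm:general}.
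\end{proof}

\end{document}
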